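# Holomorphic torsion, Čech torsion and zeta functions for compact complex manifolds

Claude

*Autonomous unpublished manuscript*

## §0 Introduction

The holomorphic torsion of a Hermitian holomorphic bundle $\mathbb V$ over a compact Hermitian manifold $X$ was introduced by Ray and Singer [R-S]. With the sign convention of [M-S], it is the alternating product of zeta-regularized determinants
$$\tau(X,\mathbb V)=\prod_q({\det}'\,\square^{0,q})^{(-1)^qq/2}.$$
Through the work of Quillen [Q] and of Bismut, Gillet and Soulé [B-G-S] it became the archimedean ingredient of the determinant of cohomology in Arakelov theory. Its real predecessor can be computed from cochains, since it equals Reidemeister torsion by the theorem of Cheeger [Ch] and Müller [Mü]. Holomorphic torsion came without such a counterpart (cf. [Lo, §4.2]).

Descriptions by zeta functions are known for special manifolds. They are due to Ray and Singer for curves, to Fried [F] for complex hyperbolic manifolds, and to Deitmar [D] and Moscovici and Stanton [M-S] for Hermitian locally symmetric manifolds. These rest on the trace formula and require homogeneous coefficients. For curves there are also the Schottky products of Zograf and of McIntyre and Takhtajan [M-T].

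In this paper we construct the Reidemeister counterpart of holomorphic torsion and prove the analogue of the Cheeger–Müller theorem. It holds for every compact complex manifold, Kähler or not, and every holomorphic bundle. We then derive two descriptions of the torsion by zeta functions.

Write $\tau(X,\mathbb V,\mathbb F)=\tau(X,\mathbb V\otimes\mathbb F)$ for a flat Hermitian bundle $\mathbb F$. This number depends on the metric. The invariant of the complex structure found by Ray and Singer is its quotient for two acyclic twists of the same rank $r$, and it is this quotient that we describe, with or without acyclicity.

Cover $X$ by finitely many small coordinate balls. For a simplex $\sigma$ of the nerve, let $A^2(U_\sigma)$ be the Hilbert space of square integrable holomorphic sections of $\mathbb V$ on the corresponding intersection. The Čech differential $\delta_{\mathbb F}$ on $\bigoplus_\sigma A^2(U_\sigma)\otimes\mathbb C^r$ is a finite matrix whose entries are restriction maps tensored with constant unitary matrices. Set $\Delta_{\mathbb F}=\delta_{\mathbb F}\delta_{\mathbb F}^*+\delta_{\mathbb F}^*\delta_{\mathbb F}$. We define the *Čech torsion* $\check\tau$ by the formula that gives Reidemeister torsion:
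$$\log\check\tau=\frac12\sum_\sigma(-1)^{\dim\sigma}\dim\sigma\ \operatorname{Tr}\Big[(\log'\Delta_{\mathbb F_1})_{\sigma\sigma}-(\log'\Delta_{\mathbb F_2})_{\sigma\sigma}\Big].\tag{0.1}$$
Here $\log'$ is the logarithm, set equal to zero on the kernel, and the subscript denotes a diagonal block. No differential operator and no analytic continuation enters (0.1).

The main result (Theorem 4.2) is that the brackets are of trace class and that
$$\frac{\tau(X,\mathbb V,\mathbb F_1)}{\tau(X,\mathbb V,\mathbb F_2)}=\check\tau\cdot\frac{R_1}{R_2}.\tag{0.2}$$
The regulator is $R_i=\prod_q|\det g_i^q|^{(-1)^q}$, where $g_i^q$ sends a harmonic $(0,q)$-form to the harmonic Čech cocycle in its class. It equals $1$ in the acyclic case.

The first consequence (Theorem 5.2) is a zeta function for every $(X,\mathbb V)$. It is an Euler product over the non-contractible closed paths in the nerve, and
$$\check Z(z)\sim\left(\frac{\tau(X,\mathbb V,\mathbb F_1)\,R_2}{\tau(X,\mathbb V,\mathbb F_2)\,R_1}\right)^2z^{\nu_1-\nu_2}\quad(z\to0),\qquad \nu_i=\sum_q(-1)^qq\,h^{0,q}(X,\mathbb V\otimes\mathbb F_i).$$
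This has the form of [M-S, Corollary 9.2], with no symmetry assumption.

The second (Theorem 6.4) is a formula of Fried's type for the Schottky manifolds $X=\Gamma\backslash\Omega$ of any dimension. Here $\Gamma$ is a free group acting on an arbitrary compact complex manifold $M\supset\Omega$. The dynamical zeta function
$$Z_{\mathbb V,\varphi}(z)=\exp\Big(-\sum_{[\gamma]\ne1}\operatorname{Tr}\varphi(\gamma)\,\chi_\gamma(\mathbb V)\frac{e^{-z\ell_\gamma}}{\mu_\gamma}\Big)\tag{0.3}$$
has as weights the Atiyah–Bott contributions of the attractors. It is meromorphic on $\mathbb C$. Whenever restriction from $M$ identifies the cohomology of $X$ with that of $\Gamma$, the value $|Z_{\mathbb V,\varphi}(0)|$ compares the Quillen metric with the Reidemeister metric.

In §1 we construct a trace on pairs of pseudolocal operators that agree locally. In §2 we show that the resulting torsion obeys the rules of Reidemeister torsion, even for complexes with essential spectrum. The analysis is in §3, which contains a Schatten class estimate for the $\bar\partial$-Neumann problem and a Mayer–Vietoris formula. The three theorems are proved in §§4–6, and §7 comments on what remains open.

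Several ideas are borrowed. Relative traces on pseudolocal operators were used for eta invariants by Higson and Roe [H-R]. The rules in §2 are modeled on Milnor's [Mi]. For real torsion, the passage from gluing to cochains appears in [Bu] and [Le]. Lemma 3.2 follows Catlin's method of bounded weights, which was applied to domains with corners in [St]. On curves, sewing by Fredholm determinants goes back to Segal [Se], and the use of nuclear transfer operators is due to Ruelle [Ru].

## §1 Operator-theoretical preparations

Let $Y$ be a compact Riemannian manifold or a finite metric graph. We embed it in $\mathbb R^m$ by functions $x_1,\dots,x_m$ that are smooth (on each closed edge, for a graph). Let $\mathbb F_1,\mathbb F_2$ be flat Hermitian bundles of rank $r$ on $Y$. Fix an integer $p\ge2$, and denote the Schatten classes by $(\mathcal S_q,\|\cdot\|_q)$.

A *$Y$-module* is a separable Hilbert space $H$ with a projection-valued measure $E\mapsto 1_E$ on $Y$. The basic example is a space of $L^2$ sections over a manifold mapping to $Y$. Put $\partial_lA=[x_l,A]$. Let $\mathfrak P(H)$ consist of the bounded operators $A$ with
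$$\partial_{l_1}\cdots\partial_{l_k}A\in\mathcal S_{2p/k}\qquad(1\le k\le2p),$$
normed by the sum of $\|A\|$ and these Schatten norms.

**Lemma 1.1.** *$\mathfrak P(H)$ is a Banach $*$-algebra, and it contains the inverse of each element that is invertible on $H$. If $E,E'\subset Y$ have disjoint closures, then*
$$\|1_EA1_{E'}\|_1\le C\max_l\|\partial_l^{2p}A\|_1.\tag{1.1}$$

*Proof.* The first assertions follow from the Leibniz rule, the identity $\partial_lA^{-1}=-A^{-1}(\partial_lA)A^{-1}$, and Hölder's inequality.

For (1.1), cut $E,E'$ into finitely many pieces. We may then assume that $\inf_Ex_l-\sup_{E'}x_l=\eta>0$ for some $l$, after changing the sign of $x_l$ if necessary. An operator $B=1_EB1_{E'}$ satisfies
$$B=\int_0^\infty e^{-tx_l}(\partial_lB)e^{tx_l}\,dt,$$
so $\|B\|_1\le\eta^{-1}\|\partial_lB\|_1$. Apply this $2p$ times. ∎

Choose $\epsilon>0$ so small that balls of radius $4\epsilon$ are contractible and have connected pairwise intersections. Partition $Y$ into finitely many Borel sets $Y_\alpha$ of diameter less than $\epsilon$. Let $B_\alpha$ be the ball of radius $4\epsilon$ about a point of $Y_\alpha$. Call $\alpha,\beta$ *adjacent* if the closures of $Y_\alpha,Y_\beta$ meet.

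We write $1_\alpha=1_{Y_\alpha}$ and $A^{\alpha\beta}=1_\alpha A1_\beta$. By (1.1), the non-adjacent blocks of an element of $\mathfrak P$ are of trace class. Finally, put $H_i=H\otimes\mathbb F_i$.

**Definition.** $\mathfrak A(H)$ is the set of pairs $A=(A_1,A_2)\in\mathfrak P(H_1)\times\mathfrak P(H_2)$ such that
$$uA_1^{\alpha\beta}-A_2^{\alpha\beta}u\in\mathcal S_1\tag{1.2}$$
for all adjacent $\alpha,\beta$ and all flat unitary isomorphisms $u:\mathbb F_1\to\mathbb F_2$ over $B_\alpha$. Its norm is the sum of the two $\mathfrak P$-norms and the supremum of the trace norms in (1.2). Choosing one such isomorphism $u_\alpha$ for each $\alpha$, we set
$$\operatorname{Tr}^\circ A=\sum_\alpha\operatorname{Tr}\big(A_1^{\alpha\alpha}-u_\alpha^{-1}A_2^{\alpha\alpha}u_\alpha\big).$$

Taking the trace over $\mathbb C^r$ first shows that the choice of $u_\alpha$ is irrelevant. Pairs of trace class operators belong to $\mathfrak A$, and for them $\operatorname{Tr}^\circ A=\operatorname{Tr}A_1-\operatorname{Tr}A_2$. Operators between two modules are regarded as operators on their sum.

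**Lemma 1.2.** *$\mathfrak A$ is a Banach $*$-algebra, and it contains the inverse of each element whose components are invertible. The functional $\operatorname{Tr}^\circ$ is a continuous trace, and $\operatorname{Tr}^\circ A^*=\overline{\operatorname{Tr}^\circ A}$.*

*Proof.* In (1.2) one may replace $B_\alpha$ by any $B_\gamma$ containing $Y_\alpha\cup Y_\beta$, because $B_\alpha\cap B_\gamma$ is connected. This gives stability under adjoints.

Modulo $\mathcal S_1$, the block $(AB)^{\alpha\beta}$ is the sum of the $A^{\alpha\gamma}B^{\gamma\beta}$ with $\gamma$ adjacent to both indices. This gives stability under products, with the required bound on the norm.

If $B=A^{-1}$, extend $u$ by zero outside $B_\alpha$. Then
$$(uB_1-B_2u)1_\alpha=-\sum_{\beta,\gamma}B_2\,(uA_1-A_2u)^{\gamma\beta}\,B_1^{\beta\alpha}.$$
If $\beta$ is adjacent to both $\alpha$ and $\gamma$, the term is of trace class by (1.2). Otherwise it is so by (1.1).

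It remains to see that $\operatorname{Tr}^\circ(ab)=\operatorname{Tr}^\circ(ba)$ for $a=A^{\alpha\beta}$, $b=B^{\beta\alpha}$. This is clear for non-adjacent indices. For adjacent ones, identify the bundles by a single $u$ and use
$$a_1b_1-a_2b_2=(a_1-a_2)b_1+a_2(b_1-b_2).\qquad∎$$

A *framing* of $H$ is a finite orthogonal decomposition into submodules, each lying over one $Y_\alpha$, together with flat unitary frames of $\mathbb F_1,\mathbb F_2$ over $B_\alpha$ for each summand. It identifies both $H_i$ with $H\otimes\mathbb C^r$. A pair is *untwisted* if it has the form $(a\otimes1,a\otimes1)$ in some framing. The diagonal blocks of $A_1^{\alpha\alpha}-u_\alpha^{-1}A_2^{\alpha\alpha}u_\alpha$ then vanish, so
$$\operatorname{Tr}^\circ A=0\qquad\text{for untwisted }A\in\mathfrak A.\tag{1.3}$$

## §2 Torsion of admissible complexes

We use Hilbert complexes of finite length in the sense of [B-L]: the differential $d$ is closed and densely defined, and $\operatorname{im}d\subset\ker d$. The operator $D=d+d^*$ is self-adjoint. The complex is exact if and only if $\Delta=D^2$ has a bounded inverse, and then $d^*\Delta^{-1}$ is a bounded contraction. If the cohomology is finite dimensional, it is represented by $\ker\Delta$, and $\Delta$ is boundedly invertible on the complement.

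By a *complex* $C$ we shall mean a pair of Hilbert complexes $C_1,C_2$ on spaces $e_1H_1,e_2H_2$. Here $H$ is a graded $Y$-module and $e\in\mathfrak A$ is an orthogonal projection of degree zero. We work in $e\mathfrak Ae$, which we again call $\mathfrak A$. Statements about $C$ refer to both members of the pair.

Let $\pi_q$ be the projection onto degree $q$, let $N=\sum q\pi_q$, and put $\operatorname{Tr}_s^\circ A=\operatorname{Tr}^\circ((-1)^NA)$. We also write
$$R(y)=(D-iy)^{-1},\qquad G_\lambda=(\Delta+\lambda)^{-1}.$$

**Definition.** $C$ is *admissible* if, for real $y$ with $|y|\to\infty$:

(a) $R(y)\in\mathfrak A$ and $\|R(y)\|_{\mathfrak A}=O(|y|^{-1})$;

(b) $\operatorname{Tr}^\circ(A\,DR(y))\to0$ for each $A\in\mathfrak A$, and this quantity is $O(|y|^{-1})$ for $A=\pi_q$.

By Lemma 1.2, all resolvents of $D$ then lie in $\mathfrak A$. So do $G_\lambda$ and $DG_\lambda$, with norms $O(\lambda^{-1})$ and $O(\lambda^{-1/2})$, and so do the homogeneous components $dG_\lambda$, $d^*G_\lambda$ of $DG_\lambda$. Since $2\Delta G_{y^2}=DR(y)+DR(-y)$, condition (b) gives, as $\lambda\to\infty$,
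$$\operatorname{Tr}^\circ(A\,\lambda G_\lambda)\to\operatorname{Tr}^\circ A,\qquad \operatorname{Tr}^\circ(\pi_q\Delta G_\lambda)=O(\lambda^{-1/2}).\tag{2.1}$$
Complexes with $d=0$ are admissible, and so are shifts and direct sums of admissible complexes.

**Lemma 2.1.** *Let $C$ be admissible.*

(i) *If $b\in\mathfrak A$ has degree one and $d+b$ is a differential, the new complex is admissible.*

(ii) *$\operatorname{Tr}_s^\circ(\lambda G_\lambda)=\operatorname{Tr}_s^\circ1$ for all $\lambda>0$. This number is zero if $C$ is acyclic.*

*Proof.* (i) With $B=b+b^*$, the new resolvent is $(1+RB)^{-1}R$. It differs from $R$ by $O(y^{-2})$ in $\mathfrak A$. Since $DR=1+iyR$, both conditions persist.

(ii) The derivative in $\lambda$ is
$$\operatorname{Tr}_s^\circ(\Delta G_\lambda^2)=\operatorname{Tr}_s^\circ(dG_\lambda\cdot d^*G_\lambda+d^*G_\lambda\cdot dG_\lambda)=0.$$
Let $\lambda$ tend to $\infty$, and in the acyclic case also to $0$. ∎

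For an acyclic admissible complex we define
$$T(C)=\frac12\int_0^\infty\operatorname{Tr}_s^\circ\Big(N\big[(1+\lambda)^{-1}-G_\lambda\big]\Big)\,d\lambda.\tag{2.2}$$
The integral converges by (2.1). If $d\in\mathfrak A$, then $\log\Delta\in\mathfrak A$ and $T(C)=\frac12\operatorname{Tr}^\circ_s(N\log\Delta)$.

**Proposition 2.2.** *Let $d_t=d+b_t$ be acyclic admissible differentials, with $b_t$ of class $C^1$ in $\mathfrak A$. Then $T$ is of class $C^1$ in $t$. If $\dot b_t=[\xi,d_t]$ for some $\xi\in\mathfrak A$ of degree zero preserving $\operatorname{dom}d$, then $\dot T=\operatorname{Re}\operatorname{Tr}_s^\circ\xi$.*

*Proof.* We drop $t$ and $\lambda$ from the notation and put $B=b+b^*$. From $\dot R=-R\dot BR$ we get
$$-\dot G=DG\,\dot B\,G+G\,\dot B\,DG.$$
The part of degree zero is $d^*G\,\dot b\,G+G\,\dot b\,d^*G$ plus its adjoint. By cyclicity and $[N,d^*]=-d^*$,
$$\operatorname{Tr}_s^\circ\big(N(d^*G\,\dot b\,G+G\,\dot b\,d^*G)\big)=-\operatorname{Tr}_s^\circ(d^*G\,\dot b\,G).$$
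This is continuous up to $\lambda=0$ and is $O(\lambda^{-3/2})$, locally uniformly in $t$. Hence $T$ is $C^1$ and
$$\dot T=-\operatorname{Re}\int_0^\infty\operatorname{Tr}_s^\circ(d^*G\,\dot b\,G)\,d\lambda.$$

Now let $\dot b=\xi d-d\xi$. We insert a factor $\mu G_\mu$, so that every factor to be permuted lies in $\mathfrak A$:
$$\begin{aligned}\operatorname{Tr}_s^\circ(\mu G_\mu\, d^*G\,\dot b\,G)&=\operatorname{Tr}_s^\circ(\mu G_\mu\cdot d^*G\cdot\xi\cdot dG)-\operatorname{Tr}_s^\circ(\mu d^*G_\mu\cdot dG\cdot\xi\cdot G)\\&=-\operatorname{Tr}_s^\circ(\mu G_\mu\,\Delta G^2\,\xi).\end{aligned}$$
Let $\mu\to\infty$ and use (2.1). As $\Delta G_\lambda^2$ is the derivative of $\lambda G_\lambda$, a second use of (2.1) gives the formula. ∎

A *morphism* is a chain map belonging to $\mathfrak A$. *Homotopies* are also required to lie in $\mathfrak A$, and both must respect the domains of the differentials. The cone $C[1]\oplus C'$ of a morphism $f:C\to C'$ of admissible complexes is admissible by Lemma 2.1. If $f$ is a quasi-isomorphism, we put $T(f)=T(\operatorname{cone}f)$.

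**Proposition 2.3.** *The following rules hold for admissible complexes.*

(i) *If $C$ is acyclic, then $T(C[1])=-T(C)$. If moreover $e$ and $d$ are untwisted in a common graded framing, then $T(C)=0$.*

(ii) *If $C'$ and $C''$ are acyclic and $C=C'\oplus C''$ has the differential $\left(\begin{smallmatrix}d'&b\\0&d''\end{smallmatrix}\right)$ with $b\in\mathfrak A$, then $T(C)=T(C')+T(C'')$.*

(iii) *Homotopic quasi-isomorphisms have the same $T$.*

(iv) *$T(\pm1)=0$, and $T(gf)=T(g)+T(f)$ for quasi-isomorphisms $f,g$.*

*Proof.* (i) This follows from Lemma 2.1(ii) and (1.3).

(ii) Replace $b$ by $tb$, $0\le t\le1$. For $t>0$, Proposition 2.2 applies with $t\xi$ the projection onto $C'$. Its supertrace vanishes by Lemma 2.1(ii). So $T$ is constant for $t>0$, and it is continuous at $0$.

(iii) Let $k\in\mathfrak A$ have degree zero and map one orthogonal summand of an acyclic complex into another. Suppose that it preserves $\operatorname{dom}d$ and that $[k,d]\in\mathfrak A$. Conjugation of $d$ by $1+tk$ then leaves $T$ unchanged, because $\xi=k$ has supertrace zero. The cones of homotopic maps are conjugate in this way.

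(iv) The Laplacian of $\operatorname{cone}(\pm1)$ is $\Delta+1$ on each of the two copies of $C$. The integrand in (2.2) is therefore $\operatorname{Tr}_s^\circ((1+\lambda)^{-1}-G_{1+\lambda})$, which vanishes by Lemma 2.1(ii). For the second assertion use
$$\begin{pmatrix}1&0\\g&1\end{pmatrix}\begin{pmatrix}f&-1\\0&g\end{pmatrix}\begin{pmatrix}1&0\\f&1\end{pmatrix}=\begin{pmatrix}0&-1\\gf&0\end{pmatrix}.$$
The middle factor has torsion $T(f)+T(g)$ by (ii). The outer factors change its cone by conjugations of the kind considered in (iii). ∎

Suppose now that $C$ is admissible with finite dimensional cohomology. The harmonic projection has finite rank, so it lies in $\mathfrak A$, and its complement $C^\perp$ is acyclic and admissible. Write $\det H=\bigotimes_q(\det H^q)^{(-1)^q}$. On the line $\det H(C_1)\otimes\det H(C_2)^{-1}$ we define
$$\|\cdot\|_C=e^{T(C^\perp)}\,|\cdot|_C,$$
where $|\cdot|_C$ is induced by harmonic representatives. For finite dimensional complexes this is the usual Reidemeister norm.

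**Corollary 2.4.** *A quasi-isomorphism $f:C\to C'$ of such complexes satisfies $\|f_*s\|_{C'}=e^{T(f)}\|s\|_C$.*

*Proof.* Let $h,h'$ be the inclusions of the harmonic spaces, and let $g$ be the isomorphism between these spaces induced by $f$. Then $fh$ and $h'g$ are homotopic by an operator of finite rank. Hence $T(f)+T(h)=T(h')+T(g)$.

Now $T(h)=T(C^\perp)$ and $T(h')=T(C'^\perp)$. A direct computation gives $|g_*s|_{C'}=e^{T(g)}|s|_C$. ∎

## §3 Analysis of the local contributions

Let $X$ be a compact Hermitian manifold of dimension $n$, and from now on take $p>4n$. Suppose given a map $X\to Y$ along which the $x_l$ are smooth, and pull the $\mathbb F_i$ back to $X$.

For $U\subset X$ open, let $L(U)$ be the pair of $L^2$ Dolbeault complexes of $\mathbb V\otimes\mathbb F_i$ on $U$, with the maximal domain for $\bar\partial$. The commutators $c_l=[D,x_l]$ are bounded odd bundle maps. We call $U$ *regular* if
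$$\|R(y)c_lR(y)\|_p=O(|y|^{-1})\qquad\text{for all }l.$$
If the $dx_l|_U$ have compact support in $U$, then $U$ is regular. Indeed, $c_lR(1)\in\mathcal S_p$ by interior elliptic regularity, and $\|c_lR(y)\|_p\le\|c_lR(1)\|_p$ for $|y|\ge1$. In particular $X$ is regular.

**Lemma 3.1.** *Consider a finite sum of complexes $L(U)$. Add to $D$ any bounded self-adjoint operator that commutes with functions on $Y$ and with the local isomorphisms $u$. Let $R$ be a resolvent of the sum with $\|R\|\le\eta$ and $\|Rc_lR\|_p\le\eta$, where $\eta\le1$. Then:*

(i) *$R\in\mathfrak A$ and $\|R\|_{\mathfrak A}\le C\eta$;*

(ii) *the differences (1.2) for $R$ have trace norm at most $C\eta^p$.*

*The constant $C$ does not depend on the added operator. In particular, $L(U)$ is admissible if $U$ is regular.*

*Proof.* We have $\partial_lR=Rc_lR$. So a $k$-fold commutator is a sum of products $Rc_{l_1}R\cdots c_{l_k}R$. Each contains $\lceil k/2\rceil$ disjoint factors $Rc_lR$, and has norm at most $C\eta^{\lceil k/2\rceil}$ in $\mathcal S_{2p/k}$. Thus $R_i\in\mathfrak P$, and (1.1) holds for $R_i$ with right side $C\eta^p$.

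Let $\alpha,\beta$ be adjacent. Choose a smooth function $\chi$ of the $x_l$, supported in $B_\alpha$ and equal to $1$ near the closure of $Y_\alpha\cup Y_\beta$. Then
$$(\chi uR_1-R_2\chi u)1_\beta=R_2\,u\,[D_1,\chi]\,R_11_\beta.$$
Since $[D_1,\chi]$ is supported away from the closure of $Y_\beta$, the right side has trace norm at most $C\eta^p$. This proves (i) and (ii), and condition (a) for regular $U$.

For condition (b), put $W=DR(y)=1+iyR(y)$. It is bounded and tends to zero strongly. Expand $\operatorname{Tr}^\circ(AW)$ in blocks $a=A^{\alpha\beta}$, $w=W^{\beta\alpha}$. The non-adjacent terms tend to zero because $a$ is of trace class. An adjacent term equals
$$\operatorname{Tr}\big((a_1-a_2)w_1\big)+\operatorname{Tr}\big(a_2(w_1-w_2)\big).$$
The first summand tends to zero and is absent for $A=\pi_q$. The second is $O(|y|^{1-p})$. ∎

*Remark.* The last step also shows that an arbitrary Hilbert complex, tensored with $\mathbb C^r$ and placed over a single point of $Y$, is admissible.

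By a *coordinate ball* we mean the unit ball of a holomorphic chart that extends to a larger ball, over which $\mathbb V$ is trivial.

**Lemma 3.2.** *Let $U$ be a finite intersection of coordinate balls, and let $P$ be its Bergman projection, extended by zero to forms of positive degree. Then $L(U)$ has no cohomology in positive degree, $D^{-1}(1-P)\in\mathcal S_p$, the set $U$ is regular, and $P\in\mathfrak A$.*

*Proof.* For the first two assertions it suffices to solve $\bar\partial v=f$, for closed $f$ of degree $q\ge1$, by an operator $f\mapsto v$ in $\mathcal S_p$. This property does not depend on the metrics. So we may assume that $U\subset\mathbb C^n$, with the Euclidean metric and trivial coefficients.

Let $\rho_j$ be the standard defining functions of the balls, and put
$$\rho=k^{-1}\log\sum_je^{k\rho_j}+t_k,\qquad\Omega_k=\{\rho<0\}.$$
Here $t_k\downarrow0$ is chosen so that $0$ is a regular value of $\rho$. The $\Omega_k\Subset U$ are smooth and pseudoconvex, and they eventually contain any compact subset of $U$. On $\Omega_k$ the gradient of $\rho$ is bounded above, and its complex Hessian is bounded below by a positive constant, uniformly in $k$.

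We use the following inequality [B-S, §2]. On a smooth bounded pseudoconvex domain, let $b\le0$ be of class $C^2$, with complex Hessian at least $\mu(z)I$, where $\mu\ge0$. Then every $v\in\operatorname{dom}\bar\partial\cap\operatorname{dom}\bar\partial^*$ of positive degree satisfies
$$\int e^b\mu\,|v|^2\le C\big(\|\bar\partial v\|^2+\|\bar\partial^*v\|^2\big),$$
with $C$ independent of the domain and of $b$. Taking $b=e^{\rho/s}-1$ on $\Omega_k$ gives
$$\int_{\rho>-s}|v|^2\le Cs\,\|Dv\|^2\qquad(s>0).\tag{3.1}$$
For large fixed $s$ this bounds the Laplacian from below in positive degree.

Next let $v$ belong to the spectral subspace of the Laplacian for $[0,\Lambda]$, where $\Lambda\ge1$, and take $s=(2C\Lambda)^{-1}$. Let $\chi$ be a compactly supported function of $\rho/s$, equal to $1$ on $\{\rho\le-s\}$. By (3.1), $\|\chi v\|^2\ge\frac12\|v\|^2$. Since $\chi v$ has compact support,
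$$\|\nabla(\chi v)\|^2\le C'\|D(\chi v)\|^2\le C''\Lambda^2\|\chi v\|^2.$$
Comparison with the Dirichlet problem on a fixed cube bounds the dimension of the spectral subspace by $C\Lambda^{2n}$.

Therefore the $j$-th singular value of the canonical solution operator on $\Omega_k$ is at most $Cj^{-1/4n}$, uniformly in $k$. Restrict $f$ to $\Omega_k$, solve there, and extend by zero. These operators are bounded in $\mathcal S_p$, and a weak limit solves $\bar\partial v=f$ on $U$.

Since $c_l$ is odd, $Pc_lP=0$. Thus
$$Rc_lR=R(1-P)c_lR+RPc_l(1-P)R,$$
which is $O(|y|^{-1})$ in $\mathcal S_p$. Finally, $P$ is the Riesz projection of $R(1)\in\mathfrak A$ at an isolated point of its spectrum, so $P\in\mathfrak A$. ∎

**Proposition 3.3.** *Let $\{U_j\}$ be a finite open covering of $X$ all of whose intersections $U_\sigma$ are regular. Let $\operatorname{Tot}=\bigoplus_\sigma L(U_\sigma)[-\dim\sigma]$ be the Čech–Dolbeault complex. Then the restriction map $\varepsilon:L(X)\to\operatorname{Tot}$ is a quasi-isomorphism, and $T(\varepsilon)=0$.*

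*Proof.* The cone of $\varepsilon$ is the augmented Čech–Dolbeault complex. With the usual signs its differential is $\bar\partial+\delta$. We deform it to $d_S=\bar\partial+S\delta$, $S\ge1$.

A partition of unity $\{\phi_j\}$ gives the operator $(\kappa v)_\sigma=\sum_j\phi_jv_{j\sigma}$. It preserves the domain of $\bar\partial$ and satisfies $\delta\kappa+\kappa\delta=1$. The operator $\omega=\bar\partial\kappa+\kappa\bar\partial$ is built from exterior multiplication by the $\bar\partial\phi_j$. It is bounded, preserves the domain, and is nilpotent because it lowers the Čech degree.

Since $d_S\kappa+\kappa d_S=S+\omega$, the operator $\kappa(S+\omega)^{-1}$ is a contraction of $d_S$, of norm $O(S^{-1})$. So the complex is acyclic and $\|D_S^{-1}\|=O(S^{-1})$.

Its torsion does not depend on $S$. This is Proposition 2.2 with $S\xi$ equal to the Čech degree, which is untwisted.

Put $y'=S+|y|$, so that $\|R_S(y)\|\le C/y'$. Let $R_0$ be the resolvent for $S=0$. Then
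$$R_S(y)=R_0(y')\Big(1-\big(S(\delta+\delta^*)+i(y'-y)\big)R_S(y)\Big),$$
and the second factor is uniformly bounded. There is a similar identity with $R_0(y')$ on the right. By regularity, $\|R_S(y)c_lR_S(y)\|_p\le C/y'$.

For large $S$, Lemma 3.1(ii) now gives $|\operatorname{Tr}^\circ(\pi_qR_S(y))|\le C(S+|y|)^{-2}$. In (2.2) we have $\operatorname{Tr}^\circ\pi_q=0$ and $G_\lambda\,d\lambda=-i(R(y)-R(-y))\,dy$ for $\lambda=y^2$. Hence $|T(\varepsilon)|\le C/S$. Let $S\to\infty$. ∎

## §4 Torsion and the Čech complex

We now take $Y=X$.

**Lemma 4.1.** *$T(L(X)^\perp)=\log\tau(X,\mathbb V,\mathbb F_1)-\log\tau(X,\mathbb V,\mathbb F_2)$. Thus $\|\cdot\|_{L(X)}$ is the quotient $\|\cdot\|_Q$ of the two Quillen norms.*

*Proof.* Fix $q$. Let $\theta(t)$ be the difference of the two heat traces in degree $q$, with zero modes omitted. The heat coefficients are local, so they are the same for both twists. Hence $\theta(t)=\theta(0)+O(t)$, where $\theta(0)$ is the value of $\operatorname{Tr}^\circ\pi_q$ on $L(X)^\perp$. We claim that
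$$\operatorname{Tr}^\circ(\pi_qG_\lambda)=\int_0^\infty e^{-\lambda t}\theta(t)\,dt.$$
The $n$-th derivatives of the two sides agree, because $G_\lambda^{n+1}$ is of trace class. All derivatives of lower order tend to zero at infinity. This proves the claim, and so
$$\int_0^\infty\operatorname{Tr}^\circ\big(\pi_q[(1+\lambda)^{-1}-G_\lambda]\big)\,d\lambda=\int_0^\infty\big(\theta(0)e^{-t}-\theta(t)\big)\frac{dt}t.$$
The right side is $-\zeta'(0)$ for $\zeta(s)=\Gamma(s)^{-1}\int_0^\infty t^{s-1}\theta(t)\,dt$. ∎

The same proof applies to any map $X\to Y$ as in §3.

Let $r_0$ be smaller than the convexity radius of $X$. We call a coordinate ball *small* if its diameter is less than $r_0/10$, and we take $\epsilon<r_0/10$ in §1. Given a finite covering by small coordinate balls, choose a point $o_\sigma$ in each nonempty $U_\sigma$. We trivialize the $\mathbb F_i$ on $U_\sigma$ by flat unitary frames on the ball of radius $r_0$ about $o_\sigma$. These are the trivializations used in (0.1).

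**Theorem 4.2.** *Let $X$ be a compact Hermitian manifold, $\mathbb V$ a Hermitian holomorphic bundle, and $\mathbb F_1,\mathbb F_2$ flat Hermitian bundles of the same rank. For every finite covering of $X$ by small coordinate balls:*

(i) *the Čech complex of Bergman spaces computes $H^*(X,\mathbb V\otimes\mathbb F_i)$;*

(ii) *the brackets in (0.1) are of trace class;*

(iii) *the holomorphic torsion and the Čech torsion are related by*
$$\frac{\tau(X,\mathbb V,\mathbb F_1)}{\tau(X,\mathbb V,\mathbb F_2)}=\check\tau\cdot\frac{R_1}{R_2}.$$

*In particular, if both $\mathbb V\otimes\mathbb F_i$ are acyclic, the Ray–Singer quotient equals $\check\tau$.*

*Proof.* By Lemma 3.2, the sum $e$ of the Bergman projections belongs to $\mathfrak A$. So does the Čech differential $\delta e$. Thus the Čech complex $\check C$ is admissible by Lemma 2.1, and the inclusion $j:\check C\to\operatorname{Tot}$ is a morphism.

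The cone of $j$ is triangular with respect to the Čech degree. Its diagonal blocks are shifts of the cones of the inclusions
$$A^2(U_\sigma)\otimes\mathbb C^r\longrightarrow L(U_\sigma).$$
These cones are acyclic by Lemma 3.2, and they are untwisted. By Proposition 2.3(i) and (ii), $j$ is a quasi-isomorphism and $T(j)=0$.

By Proposition 3.3 the same is true of $\varepsilon$. This proves (i), and Corollary 2.4 gives
$$\|\cdot\|_{L(X)}=\|\cdot\|_{\operatorname{Tot}}=\|\cdot\|_{\check C}.\tag{4.1}$$

Since the differential of $\check C$ lies in $\mathfrak A$, so does $\log'\Delta$, and
$$T(\check C^\perp)=\tfrac12\operatorname{Tr}_s^\circ(N\log'\Delta).$$
The frames chosen for $U_\sigma$ are defined on every $B_\alpha$ that meets $U_\sigma$. Hence, for any $A\in\mathfrak A$, the difference $(A_1)_{\sigma\sigma}-(A_2)_{\sigma\sigma}$ is of trace class, and its trace is $\operatorname{Tr}^\circ A_{\sigma\sigma}$.

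This proves (ii) and shows that $T(\check C^\perp)=\log\check\tau$. Finally $|\cdot|_{\check C}=(R_1/R_2)\,|\cdot|_{L(X)}$, so (iii) follows from (4.1) and Lemma 4.1. ∎

## §5 Zeta function of a covering

Let $\Delta_{\sigma\sigma'}:A^2(U_{\sigma'})\to A^2(U_\sigma)$ be the blocks of the Čech Laplacian for trivial $\mathbb F$. They are finite sums of products of restrictions and their adjoints. A block can be nonzero only if $U_\sigma,U_{\sigma'}$ meet or lie in a common ball of the covering. The corresponding block of $\Delta_{\mathbb F}$ is $\Delta_{\sigma\sigma'}$ tensored with parallel transport along the short geodesic from $o_{\sigma'}$ to $o_\sigma$.

A *closed $q$-path* of length $\ell_c=k$ is a sequence $c=(\sigma_0,\dots,\sigma_k=\sigma_0)$ of $q$-simplices whose consecutive blocks are nonzero. Put
$$\Delta_c=\Delta_{\sigma_0\sigma_1}\cdots\Delta_{\sigma_{k-1}\sigma_k}.$$
Joining the points $o_{\sigma_j}$ gives a geodesic polygon, with holonomy $\varphi_i(c)$ in $\mathbb F_i$. We call $c$ *essential* if this polygon is not contractible in $X$.

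**Lemma 5.1.** *There is a constant $C$ such that $\|\Delta_c\|_1\le C^{\ell_c}$ for every essential $c$.*

*Proof.* Some vertex $o_{\sigma_j}$ lies outside the convex ball of radius $r_0$ about $o_{\sigma_0}$. So $U_{\sigma_0}$ and $U_{\sigma_j}$ have disjoint closures. The blocks belong to the Banach algebra $\mathfrak P$, and (1.1) applies to the product of the first $j$ of them. ∎

Let $\mathcal E_q$ be the set of primitive essential closed $q$-paths, up to cyclic permutation. We define
$$\check Z(z)=\prod_q\ \prod_{c\in\mathcal E_q}\left[\frac{\det\big(1-(-z)^{-\ell_c}\,\Delta_c\otimes\varphi_1(c)\big)}{\det\big(1-(-z)^{-\ell_c}\,\Delta_c\otimes\varphi_2(c)\big)}\right]^{(-1)^qq}.$$

**Theorem 5.2.** *Under the hypotheses of Theorem 4.2:*

(i) *the product converges absolutely for large $|z|$;*

(ii) *it continues meromorphically to the complement of a compact subinterval of $(-\infty,0)$;*

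(iii) *its leading term at $z=0$ is*
$$\check Z(z)\sim\left(\frac{\tau(X,\mathbb V,\mathbb F_1)\,R_2}{\tau(X,\mathbb V,\mathbb F_2)\,R_1}\right)^2z^{\nu_1-\nu_2},\qquad\nu_i=\sum_q(-1)^qq\,h^{0,q}(X,\mathbb V\otimes\mathbb F_i).$$

*Proof.* The number of closed paths grows at most exponentially with the length, so (i) follows from Lemma 5.1.

Expand $\operatorname{Tr}^\circ(\pi_q\Delta^k)$ over the closed paths of length $k$. An inessential path contributes zero by (1.3). An essential one contributes $(\operatorname{Tr}\varphi_1(c)-\operatorname{Tr}\varphi_2(c))\operatorname{Tr}\Delta_c$. Grouping the powers of each primitive path, we obtain for large $|z|$
$$\log\check Z(z)=\operatorname{Tr}_s^\circ\big(N\log(1+\Delta/z)\big).$$

Let $\Pi$ be the harmonic projection. Then $\operatorname{Tr}_s^\circ(N\Pi)=\nu_1-\nu_2$, while $\operatorname{Tr}^\circ_sN=0$ on $\check C$ by (1.3). So for $z>0$,
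$$\log\check Z(z)=(\nu_1-\nu_2)\log z+\operatorname{Tr}_s^\circ\big(N(1-\Pi)\log(z+\Delta)\big).$$
Let $[a,b]$, with $a>0$, contain the nonzero spectrum of $\Delta$. By the holomorphic functional calculus in $\mathfrak A$, the first expression is holomorphic off $[-b,0]$. The last term of the second is holomorphic off $(-\infty,-a]$, and its value at zero is $2\log\check\tau$. This gives (ii), and (iii) follows from Theorem 4.2. ∎

## §6 Torsion and the dynamical zeta function

**6.1.** Let $M$ be a compact complex manifold and $\mathbb V$ a holomorphic bundle on $M$. Let $\Gamma$ be a finitely generated free group acting holomorphically on $(M,\mathbb V)$. Let $\Sigma$ consist of a basis of $\Gamma$ and its inverses, and write $\bar a=a^{-1}$.

We assume that the action is of *Schottky type*: there are open sets $D_a$, $a\in\Sigma$, with disjoint closures, such that
$$a(M\setminus D_{\bar a})\subset D_a.$$
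We also assume that every $\gamma\ne1$ has only nondegenerate fixed points. For Schottky actions on projective spaces and other flag manifolds, see [N] and [M-O].

For a basis element $a$, choose a smooth $t_a:M\to[0,7]$, supported in $D_a$ and equal to $7$ near $a(M\setminus D_{\bar a})$. Define $t_{\bar a}$ by
$$t_a\circ a=7-t_{\bar a}.$$
Then $t_{\bar a}$ has the same properties, and this relation holds for all $a\in\Sigma$.

Let $\Omega$ be the union of the translates of $\Omega_0=\{t_a<7\text{ for all }a\}$. A reduced word of length at least two moves $\Omega_0$ off itself. The compact set $\{t_a\le7/2\text{ for all }a\}$ meets every orbit in $\Omega$. Hence $X=\Gamma\backslash\Omega$ is a compact complex manifold. We give $X$ and the induced bundle $\mathbb V$ arbitrary Hermitian metrics.

Represent a conjugacy class $[\gamma]\neq1$ by a cyclically reduced word $\gamma=a_1\cdots a_k$. Put $\ell_\gamma=k$, let $\mu_\gamma$ be the multiplicity of $\gamma$, and set
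$$\chi_\gamma(\mathbb V)=\sum_{x\in D_{a_1},\ \gamma x=x}\frac{\operatorname{tr}(\gamma\,|\,\mathbb V_x)}{\det_{\mathbb C}\big(I-(d\gamma_x)^{-1}\big)}.$$
For $\varphi:\Gamma\to U(r)$, the zeta function $Z_{\mathbb V,\varphi}$ is defined by (0.3).

Let $Y$ be the bouquet of circles with fundamental group $\Gamma$. We map $X$ to $Y$ so that the circle $a$ is traversed while $t_a$ runs from $3$ to $4$, and everything else goes to the vertex. Two representations $\varphi_1,\varphi_2:\Gamma\to U(r)$ give bundles $\mathbb F_1,\mathbb F_2$ on $Y$.

Consider the open subsets of $M$
$$P_a=\{t_a<2\},\qquad Q_a=\{t_a>1\},$$
$$O=\bigcap_aP_a,\qquad N_a=P_a\cap Q_a,\qquad W_a=Q_a\cap aQ_{\bar a}=\{1<t_a<6\}.$$
The set $O$ and the tubes $W_a$, for $a$ in the basis, embed in $X$ and cover it. In $X$, the intersection of $O$ with $W_a$ is the disjoint union of $N_a$ and $N_{\bar a}$. All these sets are regular, since the $dx_l$ have compact support in each.

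The complex $\operatorname{Tot}$ of this covering is the total complex of
$$\partial:L(O)\oplus\bigoplus_{a\text{ basic}}L(W_a)\longrightarrow\bigoplus_{a\in\Sigma}L(N_a),\tag{6.1}$$
where $\partial(v,w)$ equals $w_a-v$ on $N_a$ and $(\bar a\otimes\varphi(\bar a))w_a-v$ on $N_{\bar a}$.

For any open $U\subset M$, let $L_0(U)$ be the maximal $L^2$ Dolbeault complex of $\mathbb V$ alone. Let $\mathcal H=H^*(M,\mathbb V)$, with zero differential, and let $\iota:\mathcal H\to L_0(M)$ choose harmonic representatives. Put
$$\widetilde L(U)=\operatorname{cone}\big(\mathcal H\to L_0(U)\big).$$
For a basis element $a$, write $a\iota-\iota a=\bar\partial h_a$ on $M$. The formula $(x,v)\mapsto(ax,\,av+h_ax)$ defines isomorphisms $\widetilde L(U)\to\widetilde L(aU)$ commuting with restriction. They generate an action of $\Gamma$.

Replacing $L$ by $\widetilde L\otimes\mathbb C^r$ in (6.1), with the copies of $\mathcal H$ over the vertex, gives a morphism $\widetilde\partial$. Its shifted cone contains $\operatorname{Tot}$ as a subcomplex. Thus
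$$\operatorname{cone}(\widetilde\partial)[-1]=\operatorname{cone}(\operatorname{res}:K\to\operatorname{Tot}),\tag{6.2}$$
where $K$ is the finite dimensional complex obtained by putting $\mathcal H\otimes\mathbb C^r$ in place of each $L$ in (6.1).

The complex $K$ is the cellular cochain complex of the subdivided bouquet, with coefficients in $\mathcal H\otimes\varphi$. We therefore obtain the *restriction map*
$$\operatorname{res}_\varphi:H^*\big(\Gamma,H^*(M,\mathbb V)\otimes\varphi\big)\longrightarrow H^*(X,\mathbb V\otimes\mathbb F),$$
and $\|\cdot\|_R=\|\cdot\|_K$ is the relative Reidemeister norm. Another choice of the $h_a$ changes $\operatorname{res}$, up to homotopy, by a unipotent automorphism of $K$. This affects neither its bijectivity nor its determinant.

**6.2.** We first record two facts about trace class maps. We write $\operatorname{sdet}$ for the alternating product of Fredholm determinants.

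**Lemma 6.1.** *Let $C_0$ be a Hilbert complex.*

(i) *The supertrace of a trace class chain endomorphism of $C_0$ equals its supertrace on the reduced cohomology $\ker d/\overline{\operatorname{im}d}$.*

(ii) *Place $C_0\otimes\mathbb C^r$ over a point of $Y$. Let $\mathcal L=(\mathcal L_1,\mathcal L_2)$ be a trace class morphism such that $1-\mathcal L$ is a quasi-isomorphism. Then $F_i(u)=\operatorname{sdet}(1-u\mathcal L_i)$ is regular and nonzero at $u=1$, and*
$$T(1-\mathcal L)=\log|F_1(1)/F_2(1)|.$$

*Proof.* (i) Let $k_0,k_1$ be the induced operators on $C_0^q/\ker d$ and on the closure of $dC_0^q$. We must show that their traces agree. They are intertwined by $d=U|d|$, with $U$ unitary. If $E$ is the spectral projection of $|d|$ for $[1/j,j]$, then $|d|E$ conjugates $Ek_0E$ into $EU^*k_1UE$. Let $j\to\infty$.

(ii) The resolvents and Riesz projections of the compact operator $\mathcal L$ are norm limits of polynomials in $\mathcal L$. They are therefore chain maps.

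Let $\Pi$ be the Riesz projection at $1$. Its range is a finite dimensional direct summand of the complex, on which $1-\mathcal L$ is both nilpotent and a quasi-isomorphism. So this summand is acyclic. Replacing $\mathcal L$ by $\mathcal L(1-\Pi)$ is then a homotopy of finite rank, and it does not change $F_i$. Thus we may assume that $1-\mathcal L$ is invertible.

Join $u=0$ to $u=1$ by a path along which $g=1-u\mathcal L$ is invertible. Apply Proposition 2.2 to $\operatorname{cone}g$, with $\xi=\dot gg^{-1}$ on the target and $\xi=0$ on the source. It gives $\dot T=\frac d{dt}\log|F_1/F_2|$, and $T(1)=0$. ∎

We shall use a parametrix on $M$. Let $\phi$ be an even Schwartz function with $\phi(0)=1$, whose Fourier transform is supported in $[-1,1]$. For small $\eta>0$ put
$$S=\phi(\eta D),\qquad\Psi=\bar\partial^*\Delta^{-1}(1-S).$$
Then $S$ is smoothing and $\bar\partial\Psi+\Psi\bar\partial=1-S$. By finite propagation speed, both operators move supports by at most $\eta$.

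Set
$$\mathbf P=\bigoplus_a\widetilde L(P_a),\qquad\mathbf Q=\bigoplus_a\widetilde L(Q_a),$$
and place both over the vertex. We define endomorphisms $\varrho$ and $\vartheta_a$ of $\mathbf P\oplus\mathbf Q$, extending each of the following maps by zero:
$$\varrho:\mathbf P\to\mathbf Q,\quad(\varrho v)_b=\sum_{a\ne b}v_a|_{Q_b};\qquad\vartheta_a:\widetilde L(Q_{\bar a})\to\widetilde L(P_a),\quad\vartheta_av=(av)|_{P_a}.$$

**Proposition 6.2.** *There are trace class chain maps $\mathcal L_a$ of $\mathbf P\oplus\mathbf Q$, boundedly homotopic to $\vartheta_a(\varrho-1)$, with the following property. Put $\mathcal L_\varphi=\sum_a\mathcal L_a\otimes\varphi(a)$. Then $1-\mathcal L_\varphi$ is a quasi-isomorphism if and only if $\widetilde\partial$ is, and in that case $T(\widetilde\partial)=T(1-\mathcal L_\varphi)$.*

*Proof.* If $U\cup U'=M$, a partition of unity gives an exact sequence
$$0\to\widetilde L(M)\to\widetilde L(U)\oplus\widetilde L(U')\to\widetilde L(U\cap U')\to0.$$
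Since $\widetilde L(M)$ is acyclic, the last map is a quasi-isomorphism of Hilbert complexes, hence a bounded homotopy equivalence. The sums of restriction maps thus give equivalences
$$\mathbf P\to\widetilde L(O),\qquad\widetilde L(P_a)\oplus\widetilde L(Q_a)\to\widetilde L(N_a),\qquad\widetilde L(Q_a)\oplus\widetilde L(aQ_{\bar a})\to\widetilde L(W_a).$$
The first two lie over the vertex and are untwisted. They and their homotopy inverses have $T=0$.

The third map does not belong to $\mathfrak A$, and we modify it. Let $\chi$ be a smooth function of $t_a$, equal to $0$ for $t_a\le2$ and to $1$ for $t_a\ge5/2$. On $\widetilde L(Q_a)$, precede the restriction by $1-(d\chi\Psi+\chi\Psi d)$. Up to finite rank, this operator is
$$(1-\chi)-\bar\partial\chi\wedge\Psi+\chi S.$$
Its component with values in $\{t_a>3\}$ is of trace class, and its other component lies over the vertex. Do the same on $\widetilde L(Q_{\bar a})$, and follow by $a\otimes\varphi(a)$.

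The resulting equivalence
$$\big(\widetilde L(Q_a)\oplus\widetilde L(Q_{\bar a})\big)\otimes\mathbb C^r\longrightarrow\widetilde L(W_a)\otimes\mathbb C^r$$
belongs to $\mathfrak A$. It is untwisted for the frames that are parallel along the edge $a$, the two summands of the source being attached to its two ends. So it too has $T=0$.

Compose $\widetilde\partial$ with these equivalences, changing the sign of the one for $O$. We get an endomorphism of $(\mathbf P\oplus\mathbf Q)\otimes\mathbb C^r$ of the form
$$\Phi_0\otimes1+\sum_{a\in\Sigma}k_a\otimes\varphi(a).$$
The term $k_a$ comes from the component $\widetilde L(Q_{\bar a})\to\widetilde L(N_a)$. It is of trace class, because it only sees the modified map on $\{5<t_{\bar a}<6\}$, apart from terms of finite rank. Before the modification this component factors through $\widetilde L(P_a)$, so $k_a$ is homotopic to $\vartheta_a$.

The other components are, up to homotopy, the restrictions from $P_a$ and $Q_a$ to $N_a$, and from $P_a$ to $N_b$ for $b\ne a$. The latter factors through $Q_b$. Hence $\Phi_0$ is homotopic to $1+\varrho$, by an untwisted homotopy over the vertex.

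Replace $\Phi_0$ by $1+\varrho$, and compose on the right with its inverse $1-\varrho$. The result is $1-\mathcal L_\varphi$, with $\mathcal L_a=k_a(\varrho-1)$. By Proposition 2.3, none of these steps changes $T$. ∎

**Lemma 6.3.** *$\operatorname{Tr}_s(\mathcal L_{a_1}\cdots\mathcal L_{a_k})$ equals $-\chi_\gamma(\mathbb V)$ if $\gamma=a_1\cdots a_k$ is cyclically reduced, and equals zero otherwise.*

*Proof.* We compute on reduced cohomology, by Lemma 6.1(i). There $\mathcal L_a$ takes values in the summand belonging to $P_a$, and on $\mathbf P$ it is
$$v\longmapsto\sum_{b\ne\bar a}(av_b)|_{P_a}.$$
So the product has no diagonal block unless the word is cyclically reduced. In that case its only diagonal block is induced by $v\mapsto(\gamma v)|_P$ on $\widetilde L(P)$, where $P=P_{a_1}$ and $\overline P\subset\gamma P$.

For small $\eta$, the homotopy $\Psi$ deforms this map into a triangular trace class map. Its diagonal entries are $\gamma$ on $\mathcal H[1]$ and $1_PS\gamma1_P$ on $L_0(P)$. Lemma 6.1(i) on $M$ gives $\operatorname{Tr}_s(\gamma|\mathcal H)=\operatorname{Tr}_s(S\gamma)$. The required supertrace is therefore
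$$-\int_{M\setminus P}\operatorname{tr}_s(S\gamma)(x,x)\,dx.$$
The fixed points of $\gamma$ in $D_{a_1}$ all satisfy $t_{a_1}=7$. Hence they are exactly the fixed points in $M\setminus P$, and none lies on its boundary. By the local computation of Atiyah and Bott [A-B], the integral tends to $\chi_\gamma(\mathbb V)$ as $\eta\to0$. ∎

**Theorem 6.4.** *Let $X=\Gamma\backslash\Omega$ and $\mathbb V$ be as in 6.1.*

(i) *For every unitary $\varphi$, the series (0.3) converges for large $\operatorname{Re}z$, and $Z_{\mathbb V,\varphi}$ continues meromorphically to $\mathbb C$.*

(ii) *Let $\varphi_1,\varphi_2$ have the same dimension, and suppose that both $\operatorname{res}_{\varphi_i}$ are bijective. Then both zeta functions are regular and nonzero at $0$, and*
$$\|\operatorname{res}_*s\|_Q=\left|\frac{Z_{\mathbb V,\varphi_1}(0)}{Z_{\mathbb V,\varphi_2}(0)}\right|\,\|s\|_R.$$

(iii) *In particular, if $H^*(M,\mathbb V)=0$ and both $\mathbb V\otimes\mathbb F_i$ are acyclic on $X$, then*
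$$\frac{\tau(X,\mathbb V,\mathbb F_1)}{\tau(X,\mathbb V,\mathbb F_2)}=\left|\frac{Z_{\mathbb V,\varphi_1}(0)}{Z_{\mathbb V,\varphi_2}(0)}\right|.$$

*Proof.* Lemma 6.3 gives $|\chi_\gamma(\mathbb V)|\le C^{\ell_\gamma}$, so the series converges for large $\operatorname{Re}z$. A class $[\gamma]$ is represented by $\ell_\gamma/\mu_\gamma$ cyclically reduced words. Hence, by the same lemma,
$$Z_{\mathbb V,\varphi}(z)=\operatorname{sdet}(1-e^{-z}\mathcal L_\varphi)^{-1}.$$
This proves (i).

Under the hypothesis of (ii), we combine (6.2), Proposition 2.3(i), Proposition 6.2 and Lemma 6.1(ii) to obtain
$$T(\operatorname{res})=-T(\widetilde\partial)=-T(1-\mathcal L_\varphi)=\log\left|\frac{Z_{\mathbb V,\varphi_1}(0)}{Z_{\mathbb V,\varphi_2}(0)}\right|.$$
By Proposition 3.3 and Lemma 4.1, $\|\cdot\|_{\operatorname{Tot}}=\|\cdot\|_Q$. Corollary 2.4 now gives (ii), and (iii) is the case $K=0$. ∎

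*Remark.* Let $M=\mathbb P^n$ and $\mathbb V=\mathcal O$. Let $\Gamma$ be generated by $\gamma=\operatorname{diag}(q_1,\dots,q_n)$ acting on $\mathbb C^n$, with $0<|q_1|<\dots<|q_n|<1$. Then $X$ is a Hopf manifold. Since the holomorphic Lefschetz number on $\mathbb P^n$ is $1$, we have for $k>0$
$$\chi_{\gamma^k}=\prod_j(1-q_j^{-k})^{-1},\qquad\chi_{\gamma^{-k}}=1-\prod_j(1-q_j^k)^{-1}.$$
Let $\varphi(\gamma)=w$, with $|w|=1$ and $w\ne1$. Then $\mathbb F$ is acyclic on $X$, because $1-w\gamma$ is invertible on the Laurent series representing $H^*(\mathbb C^n\setminus0,\mathcal O)$. The complex $K$ is acyclic with torsion $|1-w|^{-1}$. Theorem 6.4 gives, for any Hermitian metric,
$$\tau(X,\mathcal O,\mathbb F)=c\,\Bigg|\prod_{m_1,\dots,m_n\ge0}\frac{\big(1-w\,q_1^{m_1+1}\cdots q_n^{m_n+1}\big)^{(-1)^n}}{1-w^{-1}q_1^{m_1}\cdots q_n^{m_n}}\Bigg|,$$
with $c$ independent of $w$. For $n=1$ this agrees with the theta function formula of [R-S]. For $n=2$ it is the elliptic gamma function, known from one-loop computations on Hopf surfaces [A-C-M].

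## §7 Closing remarks

**(1)** At a finite place, the norm on the determinant of cohomology is defined by the Čech complex of an integral model, that is, by the unit balls in spaces of sections over affinoids. Theorem 4.2 says that the relative Quillen norm arises in the same way, with Bergman spaces in place of those lattices.

**(2)** All our results compare two flat twists. The torsion of a single twist contains a local term, which cancels in the quotient and which we have not computed. Also, on a locally symmetric manifold the function $\check Z$ is a different object from the geodesic zeta function of [M-S]. Theorem 5.2 does not settle the question raised in [M-S, §10] about the continuation of the latter.

**(3)** Anosov subgroups of complex semisimple groups give further compact complex manifolds of the form $\Gamma\backslash\Omega$ (see [D-S]). We expect an analogue of Theorem 6.4 for them, with $\chi_\gamma(\mathbb V)$ summed over the fixed points in the attracting union of Schubert varieties. The results of §§1–4 apply to these manifolds. What is missing is a substitute for Proposition 6.2 when $\Gamma$ is not free.

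## References

[A-C-M] Assel, B., Cassani, D., Martelli, D.: *Localization on Hopf surfaces.* arXiv:1405.5144.

[A-B] Atiyah, M. F., Bott, R.: *A Lefschetz fixed point formula for elliptic complexes, I, II.* Ann. Math. 86, 374–407 (1967); 88, 451–491 (1968).

[B-G-S] Bismut, J.-M., Gillet, H., Soulé, C.: *Analytic torsion and holomorphic determinant bundles, I–III.* Commun. Math. Phys. 115 (1988).

[B-S] Boas, H. P., Straube, E. J.: *Global regularity of the $\bar\partial$-Neumann problem: a survey of the $L^2$-Sobolev theory.* arXiv:math/9612204.

[B-L] Brüning, J., Lesch, M.: *Hilbert complexes.* J. Funct. Anal. 108, 88–132 (1992).

[Bu] Bunke, U.: *Equivariant torsion and $G$-CW-complexes.* Geom. Funct. Anal. 9 (1999).

[Ch] Cheeger, J.: *Analytic torsion and the heat equation.* Ann. Math. 109, 259–322 (1979).

[D] Deitmar, A.: *Holomorphic torsion and closed geodesics.* arXiv:1409.1004.

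[D-S] Dumas, D., Sanders, A.: *Geometry of compact complex manifolds associated to generalized quasi-Fuchsian representations.* Geom. Topol. 24 (2020).

[F] Fried, D.: *Torsion and closed geodesics on complex hyperbolic manifolds.* Invent. Math. 91, 31–51 (1988).

[H-R] Higson, N., Roe, J.: *K-homology, assembly and rigidity theorems for relative eta invariants.* Pure Appl. Math. Q. 6 (2010).

[Le] Lesch, M.: *A gluing formula for the analytic torsion on singular spaces.* arXiv:1203.2793.

[Lo] Lott, J.: *The Ray–Singer torsion.* arXiv:2309.05688.

[M-T] McIntyre, A., Takhtajan, L. A.: *Holomorphic factorization of determinants of Laplacians on Riemann surfaces and a higher genus generalization of Kronecker's first limit formula.* arXiv:math/0410294.

[M-O] Miebach, C., Oeljeklaus, K.: *Schottky groups acting on homogeneous rational manifolds.* arXiv:1510.01076.

[Mi] Milnor, J.: *Whitehead torsion.* Bull. Amer. Math. Soc. 72, 358–426 (1966).

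[M-S] Moscovici, H., Stanton, R. J.: *Holomorphic torsion and geometric zeta functions for certain Hermitian locally symmetric manifolds.* arXiv:1802.08886.

[Mü] Müller, W.: *Analytic torsion and R-torsion of Riemannian manifolds.* Adv. Math. 28, 233–305 (1978).

[N] Nori, M. V.: *The Schottky groups in higher dimensions.* Contemp. Math. 58, Part I (1986).

[Q] Quillen, D.: *Determinants of Cauchy–Riemann operators over a Riemann surface.* Funct. Anal. Appl. 19, 31–34 (1985).

[R-S] Ray, D. B., Singer, I. M.: *Analytic torsion for complex manifolds.* Ann. Math. 98, 154–177 (1973).

[Ru] Ruelle, D.: *Zeta-functions for expanding maps and Anosov flows.* Invent. Math. 34, 231–242 (1976).

[Se] Segal, G.: *The definition of conformal field theory.* In: Topology, Geometry and Quantum Field Theory, Cambridge Univ. Press (2004).

[St] Straube, E. J.: *Plurisubharmonic functions and subellipticity of the $\bar\partial$-Neumann problem on non-smooth domains.* Math. Res. Lett. 4 (1997).
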